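\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\def\Z{\mathbf{Z}}
\def\C{\mathbf{C}}
\def\F{\mathbf{F}}
\def\E{\mathbf{E}}
\def\CC{\mathcal{C}}
\def\En{\mathcal{E}}
\DeclareMathOperator{\Rep}{rep}
\DeclareMathOperator{\ab}{ab}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\st}{st}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Sym}{\mathrm{Sym}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\title[Representation growth of expanders]{The representation growth of expanders, and expanding powers of alternating groups}
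\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Wigderson asked how many irreducible representations of degree at most $k$ a finite group can have if it has $d$ generators with spectral gap $\epsilon$, and whether the number is at most exponential in $k$. Jezernik recently bounded its logarithm by $(d-1)k\log k+O_\epsilon(dk)$, while the known examples give linear growth. We show that the true order is $k\log k$, so the exponential bound is false. More precisely, for every $d\geq2$ the coefficient of $(d-1)k\log k$ lies asymptotically between $1-O(\epsilon^{1/7})$ and $1-\epsilon/2$. The lower bound comes from powers of alternating groups. We prove that $\Alt(n)^t$ is a $d$-generated expander for $t$ up to $(n!)^{(1-\eta)(d-1)}$, for any fixed $\eta>0$, which is false for $\eta=0$. The coordinates of the generators are permutations lying in one coset of a Reed--Solomon code. As a by-product, every $d$-generated power of a nonabelian finite simple group other than a Suzuki group has $O(d)$ generators with an absolute spectral gap, as conjectured by Lubotzky and Shomroni.
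\end{abstract}

\maketitle

\section{Introduction}

\subsection{Expanding sequences}

Let $\Sigma=(s_1,\dots,s_d)$ be a tuple of elements of a finite group $G$. Its \emph{spectral gap} is the least eigenvalue of
\[
    1-\frac1{2d}\sum_{l=1}^d\left(s_l+s_l^{-1}\right)
\]
in the nontrivial irreducible representations of $G$. This is the usual normalized spectral gap of the Cayley graph, and a tuple with positive gap generates $G$. As in \cite{Pis17,Jez26}, we let $\CC_{d,\epsilon}$ be the class of finite groups that have a $d$-tuple with gap at least $\epsilon$. This class is closed under quotients. A sequence of groups is \emph{$d$-expanding} if it lies in $\CC_{d,\epsilon}$ for a fixed $\epsilon>0$.

A spectral gap keeps inequivalent representations far from each other, and so it limits their number. Let $\Rep_k(G)$ count the irreducible complex representations of $G$ of degree at most $k$, and put
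\[
    R_{d,\epsilon}(k)=\sup_{G\in\CC_{d,\epsilon}}\log\Rep_k(G).
\]
The subject of this paper is the following question.

\begin{question}[Wigderson, see {\cite[Sec.~1]{Pis17}}, {\cite[Question~4.3]{Sab25}}, {\cite[Question~1.2]{Jez26}}]\label{q:wig}
How fast does $R_{d,\epsilon}(k)$ grow with $k$? Is it $O_{d,\epsilon}(k)$?
\end{question}

De la Harpe, Robertson and Valette \cite{HRV93} proved that $R_{d,\epsilon}(k)=O_\epsilon(dk^2)$.\footnote{Constants in $O(\cdot)$, $\Theta(\cdot)$ and $\ll$ depend only on the parameters shown as subscripts.} Meshulam and Wigderson \cite{MW04} obtained a linear bound for monomial groups, and wreath products of Lubotzky and \.Zuk \cite{LZ03} show that $R_{d,\epsilon}(k)$ is at least linear when $d$ is large and $\epsilon$ is small. Pisier \cite{Pis17} showed that the quadratic bound is sharp in a wider setting that allows infinite groups. For finite groups, Jezernik \cite[Th.~1.3]{Jez26} recently proved that
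\begin{equation}\label{eq:jez}
    R_{d,\epsilon}(k)\leq(d-1)k\log k+O_\epsilon(dk).
\end{equation}
He also proved a linear bound for groups without large alternating sections, and left open whether the logarithm is needed in general.

\subsection{The order of growth}

We show that it is needed, already for two generators. We also improve the leading coefficient in \eqref{eq:jez} for every $\epsilon$, and show that $d-1$ is the correct limit as $\epsilon\to0$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that for all $d\geq2$ and $0<\epsilon\leq1$,
\[
    \left(1-C\epsilon^{1/7}\right)(d-1)k\log k\ \leq\ R_{d,\epsilon}(k)\ \leq\ \left(1-\frac\epsilon2\right)(d-1)k\log k+O_\epsilon(dk).
\]
The upper bound holds for all $k\geq1$, and the lower bound for all $k\geq k_0(\epsilon)$.
\end{theorem}

The lower bound has content only for small $\epsilon$, but a gap can be enlarged at the cost of a constant factor in the number of generators. This gives the following answer to Question~\ref{q:wig}.

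\begin{corollary}\label{cor:order}
Let $0<\epsilon<1$. There is $d_0(\epsilon)$ such that, for $d\geq d_0(\epsilon)$ and all large $k$,
\[
    R_{d,\epsilon}(k)=\Theta_\epsilon(dk\log k).
\]
If $\epsilon$ is below an absolute constant, then one can take $d_0(\epsilon)=2$.
\end{corollary}

Some condition on $d$ is unavoidable, since $\CC_{d,\epsilon}$ is finite when $\epsilon$ exceeds the Alon--Boppana bound $1-\sqrt{2d-1}/d$. What we do not determine is the exact dependence of the leading coefficient on $\epsilon$. In particular, we do not know whether $\epsilon^{1/7}$ can be replaced by $\epsilon$ in Theorem~\ref{thm:main}.

\subsection{Powers of simple groups}

\subsubsection*{Alternating groups}
The group $\Alt(n)^t$ has at least $t$ irreducible representations of degree $n-1$, so it is enough to find expanding powers with very many factors. For a nonabelian finite simple group $S$, let $t_d(S)$ be the largest $t$ such that $S^t$ is $d$-generated. By Hall's formula \cite{Hal36}, $t_d(S)\leq|S|^{d-1}$, and $\log t_d(\Alt(n))\sim(d-1)n\log n$ \cite[Prop.~2.10]{Jez26}.

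Kassabov \cite{Kas07} proved that the groups $\Alt(n)$ themselves expand. The largest expanding powers known so far are those of Bartholdi and Kassabov \cite{BK25}, in which $\log t$ is an arbitrary fixed power of $\log n$. Jezernik asked whether $t$ can be a fixed positive power of $n!$ \cite[Question~1.12]{Jez26}. It can, and every exponent below $d-1$ occurs.

\begin{theorem}\label{thm:alt}
There is an absolute constant $0<c\leq1$ with the following property. Let $0<\eta<1$, $n\geq n_0(\eta)$ and $d\geq2$. If
\[
    \log t\leq(1-\eta)(d-1)n\log n,
\]
then $\Alt(n)^t$ has a generating $d$-tuple with spectral gap at least $c\eta^7$.
\end{theorem}

In the other direction, Proposition~\ref{prop:subgroups} shows that $\Alt(n)^t\in\CC_{d,\epsilon}$ forces
\[
    \log t\leq(d-1-d\epsilon/2)\,n\log n+O(dn).
\]
This sharpens \cite[Th.~1.13]{Jez26}, which has $\epsilon/160$ in place of $d\epsilon/2$.

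The maximal powers $\Alt(n)^{t_d(\Alt(n))}$ are not $d$-expanding, and whether they expand with more generators is left open in \cite[Ex.~6.5]{Jez26}. One more generator suffices.

\begin{corollary}\label{cor:ceiling}
For every $d\geq2$, the groups $\Alt(n)^{t_d(\Alt(n))}$ with $n\geq5$ are $(d+1)$-expanding.
\end{corollary}

\subsubsection*{Other simple groups}
Lubotzky and Shomroni \cite[Th.~1.2]{LS26} proved that if $S$ is a nonabelian finite simple group that is neither alternating nor Suzuki, then each $d$-generated power of $S$ has $O(d)$ generators with gap $\gg d^{-\log_23}$. They conjectured that for all $S$ the gap can be taken to be an absolute constant \cite[Conj.~1.4]{LS26}. For $\SL_m(\F_p)$ with $m\geq3$ and $p\geq5$ fixed, a gap independent of $d$ is due to Salehi Golsefidy and Li, see \cite[Th.~1.3]{LS26}. One step of our construction works for every simple group, and combined with Theorem~\ref{thm:alt} and \cite{LS26} it gives the following.

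\begin{theorem}\label{thm:simple}
There is an absolute constant $C$ such that every $d$-generated power of a nonabelian finite simple group, other than a Suzuki group, has a generating tuple of length at most $Cd$ with spectral gap at least $1/C$.
\end{theorem}

The Suzuki groups are excluded only because the input we take from \cite{LS26} excludes them. That paper reports that a companion paper supplies this input, and granting this, our proof covers them too.

\subsection{Three steps of the construction}

We index the factors of the power by a set $T$, and take a vector that is almost fixed by the generators. The goal is to show that it is almost fixed by larger and larger subgroups. Kassabov's theorem takes care of the diagonal, so the problem is to tell the factors apart.

\subsubsection*{Affine functions}
An involution $b$ of a simple group $S$ and a function $f\colon Z\to\F_2$ define an element $b^f$ of $S^Z$. We show that a vector is almost fixed by $S^Z$ once it is almost fixed by the elements $b^f$, with $f$ running through a vector space that contains $1$ and separates points. The constants do not depend on $Z$. The proof is an induction on the dimension, in the manner of Carlen, Carvalho and Loss \cite{CCL03}. It uses the $2\times2$ case of the estimate on rows and columns in \cite[Sec.~3]{LS26}.

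\subsubsection*{Permutations as codewords}
It remains to get such a space from few generators. Alon, Lubotzky and Wigderson \cite{ALW01} showed that a few orbits of a group can form a good code, and hence an expanding subset of a vector space. On its own this yields only exponentially many factors. The additional logarithm comes from the size of the alphabet. A permutation $h$ of $\F_q$ is a word of length $q$ over an alphabet of size $q$, and conjugating diagonal elements by $h$ gives access to $\lambda\circ h$ for \emph{every} $\F_2$-linear functional $\lambda$. By the pigeonhole principle, about $q^{(1-\eta)q}$ permutations lie in one coset of a Reed--Solomon code of rate $1-\eta$. This code is invariant under translations, which are diagonal elements. So a single generator and the diagonal produce a Reed--Solomon code concatenated with a Hadamard code, the small-bias set of \cite{AGHP92}.

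\subsubsection*{Packing}
Finally, we cut $n$ points into about $1/\eta$ blocks of size $q$, and store one permutation of $\F_q$ in almost every block of $d-1$ generators. The last generator is a shift. Storing many elements in one and retrieving them by short words is in the spirit of the Neumann embedding theorem \cite{NN59}, but here almost no space may be left unused.

\subsection{Reader's guide}

Section~\ref{sec:affine} treats powers of arbitrary simple groups. Section~\ref{sec:alt} contains the construction and proves Theorem~\ref{thm:alt}, Corollary~\ref{cor:ceiling} and Theorem~\ref{thm:simple}. Section~\ref{sec:growth} turns to representation growth and proves Theorem~\ref{thm:main} and Corollary~\ref{cor:order}. The structural results of \cite{Jez26} are used only for the upper bound there.

\section{Affine functions on powers of simple groups}\label{sec:affine}

In this section $S$ is a nonabelian finite simple group. We fix notation, show that affine functions control a power of $S$, and then replace the set of all affine functions by a code. We use one fact about $S$, which is elementary for alternating groups.
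\begin{itemize}
\item[(I)] \emph{Involution width.} Every element of $S$ is a product of at most four involutions \cite{Mal18}.
\end{itemize}

\subsection{Displacements}

Given a finite-dimensional unitary representation $\rho$ of a finite group $G$ and a vector $v$, write
\[
    \delta(g)=\|\rho(g)v-v\|,\qquad \delta(A)=\max_{g\in A}\delta(g),\qquad \En(\Sigma)=\frac1{2d}\sum_{l=1}^d\delta(s_l)^2
\]
for an element $g$, a subset $A$ and a $d$-tuple $\Sigma$. We have $\delta(gh)\leq\delta(g)+\delta(h)$ and $\delta(g^{-1})=\delta(g)$. For $H\leq G$, let $P_H$ be the orthogonal projection onto the $H$-fixed vectors. It is the average of $\rho$ over $H$, so
\begin{equation}\label{eq:proj}
    \|v-P_Hv\|\leq\delta(H)\leq2\|v-P_Hv\|.
\end{equation}
If $\Sigma$ is a tuple in $H$ with gap at least $\epsilon$, then decomposing $\rho|_H$ gives
\begin{equation}\label{eq:gap}
    \epsilon\|v-P_Hv\|^2\leq\En(\Sigma),\qquad\text{and hence}\qquad\delta(H)^2\leq4\En(\Sigma)/\epsilon.
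\end{equation}
Conversely, the gap of a tuple $\Sigma$ in $G$ is the minimum of $\En(\Sigma)$ over the unit vectors of the nontrivial irreducible representations of $G$. We write $\E$ for a uniform average.

\subsection{Affine functions}

Regard $S^Z$ as the group of functions $Z\to S$. For $g\in S$ and $f\colon Z\to\F_2$, let $g^f\in S^Z$ be equal to $g$ where $f=1$ and trivial elsewhere. The map $g\mapsto g^f$ is a homomorphism. If $b$ is an involution, then so is $f\mapsto b^f$, and we write $b^V$ for the image of a subspace $V\leq\F_2^Z$.

\begin{proposition}\label{prop:affine}
Let $Z$ be a finite nonempty set, and let $V\leq\F_2^Z$ be a subspace that contains the constant function $1$ and separates the points of $Z$. For every vector of every unitary representation of $S^Z$,
\[
    \delta(S^Z)\ll\max_b\delta(b^V),
\]
where $b$ runs over the involutions of $S$. The implied constant is absolute.
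\end{proposition}

The main case is that of a vector space $Z$. For $0\neq u\in Z$, let $G_u\leq S^Z$ consist of the functions invariant under translation by $u$. The next lemma says that the fixed spaces of these subgroups hardly overlap.

\begin{lemma}\label{lem:overlap}
Let $Z$ be a finite vector space over $\F_2$. In every nontrivial irreducible representation of $S^Z$ we have $\|\sum_{u\neq0}P_{G_u}\|\leq5/2$.
\end{lemma}

\begin{proof}
Write the representation as $\bigotimes_{z\in Z}\pi_z$, and let $\Lambda\neq\emptyset$ be the set of $z$ with $\pi_z$ nontrivial. The group $G_u$ is a product of diagonal copies of $S$, one for each pair $\{z,z+u\}$. By Schur's lemma, it has no nonzero fixed vectors unless $\pi_{z+u}\cong\bar\pi_z$ for all $z$. Let $U$ be the set of $u\neq0$ with this property. For $u\in U$ the fixed space is a line, spanned by a unit vector $\xi_u$. As $\Lambda+u=\Lambda$ for all $u\in U$, we have $|U|\leq|\Lambda|-1$. We may assume that $|U|\geq2$.

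Let $u,u'\in U$ be distinct. Then $\Lambda$ is a union of $j=|\Lambda|/4$ cosets of $\langle u,u'\rangle$, and both $\xi_u$ and $\xi_{u'}$ are tensor products over these cosets. On a coset $\{z,z+u,z+u',z+u+u'\}$ the representation is $\pi\otimes\bar\pi\otimes\bar\pi\otimes\pi$, where $\pi$ has degree $m\geq2$. In terms of an orthonormal basis, the factors of $\xi_u$ and $\xi_{u'}$ are, up to phases,
\[
    \frac1m\sum_{i,i'}e_i\otimes\bar e_i\otimes\bar e_{i'}\otimes e_{i'}
    \qquad\text{and}\qquad
    \frac1m\sum_{i,i'}e_i\otimes\bar e_{i'}\otimes\bar e_i\otimes e_{i'} .
\]
Their inner product is $1/m$, so $|\langle\xi_u,\xi_{u'}\rangle|\leq2^{-j}$. The norm in the lemma equals the norm of the Gram matrix of the $\xi_u$. Taking row sums, it is at most $1+(4j-2)2^{-j}$, which is at most $5/2$ for every integer $j\geq1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:affine}]
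Evaluation embeds $Z$ in the dual space $V^*$. Restriction of functions maps $S^{V^*}$ onto $S^Z$, and affine functions on $V^*$ restrict to elements of $V$. So we may assume that $Z=\F_2^N$ with $N\geq1$, and that $V$ is the space of affine functions. Put $G=S^Z$. For a nonzero linear functional $\ell$, let $H_\ell\cong S^2$ be the group of functions that factor through $\ell$. We claim that
\begin{equation}\label{eq:kappa}
    \E_{\ell}\|v-P_{H_\ell}v\|^2\geq\kappa_N\|v-P_Gv\|^2,\qquad\text{where}\quad\kappa_N=\prod_{j=2}^N\left(1-\frac{5/2}{2^j-1}\right).
\end{equation}
For $N=1$ we have $H_\ell=G$. For $N\geq2$, choose $u\neq0$ uniformly, and then $\ell\neq0$ uniformly subject to $\ell(u)=0$. By symmetry, $\ell$ is uniform. The induction hypothesis for $G_u\cong S^{Z/\langle u\rangle}$, followed by Lemma~\ref{lem:overlap} in each irreducible constituent, gives
\[
    \E_{\ell}\|v-P_{H_\ell}v\|^2\geq\kappa_{N-1}\E_u\|v-P_{G_u}v\|^2\geq\kappa_{N-1}\left(1-\frac{5/2}{2^N-1}\right)\|v-P_Gv\|^2.
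\]
This proves \eqref{eq:kappa}. The factors of $\kappa_N$ are positive and their infinite product converges to a positive number. So $\delta(G)\ll\max_\ell\delta(H_\ell)$ by \eqref{eq:proj}. Finally, each element of $H_\ell$ has the form $g^\ell h^{1+\ell}$, and by (I) this is a product of at most eight elements $b^f$ with $f\in V$.
\end{proof}

\subsection{Codes}

A subspace $W\leq A^I$, where $A$ is a finite vector space over $\F_2$, has \emph{distance at least $\theta$} if each nonzero word of $W$ has at least $\theta|I|$ nonzero entries. The following is the familiar link between codes and abelian Cayley graphs.

\begin{lemma}\label{lem:code}
Let $W\leq A^I$ have distance at least $\theta>0$, and let $z\mapsto w_z$ be any map from a finite set $Z$ to $W$. For $i\in I$ and $\lambda\in A^*$ put $f_{i,\lambda}(z)=\lambda(w_z(i))$, and let $V_0\leq\F_2^Z$ be the span of these functions. Then for every involution $b\in S$ and every vector of a unitary representation of $S^Z$,
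\[
    \delta(b^{V_0})^2\leq\frac2\theta\,\E_{i,\lambda}\,\delta(b^{f_{i,\lambda}})^2 .
\]
\end{lemma}

\begin{proof}
Every character of $V_0$ has the form $f\mapsto(-1)^{\sum_{z\in Z'}f(z)}$ with $Z'\subseteq Z$. Its value at $f_{i,\lambda}$ is $(-1)^{\lambda(w(i))}$, where $w=\sum_{z\in Z'}w_z\in W$. If the character is nontrivial, then $w\neq0$. The average of these values is the proportion of zero entries of $w$, which is at most $1-\theta$. So the tuple $(f_{i,\lambda})$ has gap at least $\theta$ in $V_0$, and \eqref{eq:gap} applies.
\end{proof}

We get codes from the Gilbert--Varshamov argument.
\begin{itemize}
\item[(V)] For $0<\theta<1$, there is a linear code $W\leq\F_q^r$ of distance at least $\theta$ whose index is at most the number of words with at most $\theta r$ nonzero entries.
\end{itemize}
Indeed, if $W$ is maximal of distance at least $\theta$, then every coset of $W$ contains such a word.

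As a first application, we pass from one power of $S$ to much larger ones while losing only a constant factor in the gap. The amplification in \cite{LS26} loses a power of $r$ here.

\begin{proposition}\label{prop:amplify}
There is an absolute constant $c'>0$ such that if $S^m\in\CC_{D,\epsilon}$ with $m\geq2$, then $S^{m^r}\in\CC_{12rD,\,c'\epsilon}$ for every $r\geq1$.
\end{proposition}

\begin{proof}
Let $A=\F_2^s$ with $2^s\leq m<2^{s+1}$. Then $S^A$ has a $D$-tuple $\Sigma_0$ with gap at least $\epsilon$. At most $2^{0.82\cdot12r}$ binary words of length $12r$ have weight at most $3r$, so (V) gives a binary code of length $12r$, distance at least $1/4$ and dimension at least $2r$. Using it in each of the $s$ coordinates of $A$, we get $W\leq A^{12r}$ of distance at least $1/4$ with $|W|\geq2^{2rs}\geq m^r$.

The $i$th coordinate map $W\to A$ induces a homomorphism $S^A\to S^W$, with image $H_i$. Let $\Sigma$ be the concatenation of the $12r$ images of $\Sigma_0$, and take a unit vector in a nontrivial irreducible representation of $S^W$. By \eqref{eq:gap}, $\E_i\delta(H_i)^2\leq4\En(\Sigma)/\epsilon$. Apply Lemma~\ref{lem:code} with $Z=W$ and $w_z=z$. Both $b^{f_{i,\lambda}}$ and $b^1$ lie in $H_i$, so $V=V_0+\langle1\rangle$ satisfies $\delta(b^V)^2\ll\En(\Sigma)/\epsilon$. This space separates points, and Proposition~\ref{prop:affine} gives $1\leq\delta(S^W)^2\ll\En(\Sigma)/\epsilon$.
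\end{proof}

\section{Expanding powers of alternating groups}\label{sec:alt}

In this section we prove Theorem~\ref{thm:alt}. We first choose the index set $T$ and explain how it is used, then construct the generators, and finally estimate their gap. Permutations act on the left, and $\Delta$ denotes the diagonal embedding of a group in its power. We rely on two known results.
\begin{itemize}
\item[(K)] \emph{Kassabov's theorem} \cite{Kas07}. There are absolute constants $D$ and $\epsilon_0>0$ with $\Alt(q)\in\CC_{D,\epsilon_0}$ for all $q\geq5$.
\item[(O)] Every element of $\Alt(q)$ with $q\geq5$ is a commutator \cite{Ore51}.
\end{itemize}

\subsection{Permutations as codewords}

Let $q\geq16$ be a power of $2$, and put $X=\F_q$. We identify a tuple $h=(h_1,\dots,h_r)\in\Alt(X)^r$ with the word $(i,x)\mapsto h_i(x)$ in $X^{[r]\times X}$. A code in this space is \emph{translation invariant} if it is preserved by the substitutions $(i,x)\mapsto(i,x+y)$ for $y\in X$.

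\begin{lemma}\label{lem:coset}
Let $M\geq2$ and $r\geq1$. There are a translation invariant linear code $W\leq X^{[r]\times X}$ of distance at least $M^{-2}$, and a set $T\subseteq\Alt(X)^r$ contained in one coset of $W$, such that
\[
    \log|T|\geq rq\left(\left(1-\frac2M\right)\log q-3\right).
\]
\end{lemma}

\begin{proof}
Let $W_1\leq X^X$ be the Reed--Solomon code of polynomials of degree less than $q-\lfloor q/M\rfloor$. It is translation invariant, and it has distance at least $1/M$ and index at most $q^{q/M}$. By (V), there is $W_2\leq X^r$ of distance at least $1/M$ and index at most $2^rq^{r/M}$. Let $W$ consist of the words $w$ with $w(i,\cdot)\in W_1$ for all $i$ and $w(\cdot,x)\in W_2$ for all $x$. It is translation invariant. A nonzero word has at least $q/M$ nonzero columns, each with at least $r/M$ nonzero entries. The index of $W$ is at most $2^{rq}q^{2rq/M}$, so one of its cosets contains at least $(q!/2)^r2^{-rq}q^{-2rq/M}$ elements of $\Alt(X)^r$. Now use $\log q!\geq q\log q-q$.
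\end{proof}

Fix such $W$ and $T$. Let $\Omega$ be a finite set containing $Y=X\times[5]$, and put $G=\Alt(\Omega)^T$. We embed
\[
    B=\Alt(5)^{X\times T}
\]
in $G$ as follows. In the coordinate $h\in T$, an element $g\in B$ acts by $(x,j)\mapsto(x,g(x,h)j)$ on $Y$, and trivially outside $Y$. The next proposition is the heart of the construction.

\begin{proposition}\label{prop:core}
Let $\gamma_1,\dots,\gamma_r\in G$, and suppose that for each $h\in T$, the coordinate $h$ of $\gamma_i$ acts on $Y$ by $(x,j)\mapsto(h_i(x),j)$. For every vector of every unitary representation of $G$,
\[
    \delta(B)^2\ll M^2\left(\delta\bigl(\Delta(\Alt(Y))\bigr)^2+\E_i\,\delta(\gamma_i)^2\right).
\]
\end{proposition}

\begin{proof}
Put $Z=X\times T$ and $\delta_Y=\delta(\Delta(\Alt(Y)))$, and fix $h^0\in T$. For $z=(x,h)\in Z$, define the word
\[
    w_z(i,y)=h_i(x+y)-h^0_i(x+y).
\]
It is a translate of $h-h^0$, so it lies in $W$. As in Lemma~\ref{lem:code}, let $V_0$ be the span of the functions $f_{i,y,\lambda}(z)=\lambda(w_z(i,y))$, where $\lambda\colon X\to\F_2$ is additive. Let $V_1$ be the space of all functions $Z\to\F_2$ that depend only on $x$. Then $V=V_0+V_1$ contains $1$, and it separates points. Indeed, $V_1$ separates points with different $x$, and for fixed $x$ the word $w_{(x,h)}$ determines $h$.

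Let $b\in\Alt(5)$ be an involution. Then $b^{V_1}\leq\Delta(\Alt(Y))$, and we regard each $\lambda$ as an element of $V_1$. Let $u_y\in\Delta(\Alt(Y))$ be the translation $(x,j)\mapsto(x+y,j)$, which is even since $4$ divides $q$. The permutations making up $\gamma_i$ preserve $Y$, and $b^\lambda$ is supported on $Y$. Hence
\[
    u_y^{-1}\gamma_i^{-1}\,b^\lambda\,\gamma_iu_y=b^f,\qquad\text{where}\quad f(x,h)=\lambda(h_i(x+y)).
\]
Since $f-f_{i,y,\lambda}\in V_1$, it follows that $\delta(b^{f_{i,y,\lambda}})\leq2\delta(\gamma_i)+4\delta_Y$. Lemma~\ref{lem:code} with $\theta=M^{-2}$ now gives
\[
    \delta(b^V)^2\leq\left(\delta(b^{V_0})+\delta_Y\right)^2\ll M^2\left(\delta_Y^2+\E_i\,\delta(\gamma_i)^2\right),
\]
and Proposition~\ref{prop:affine} for $S=\Alt(5)$ completes the proof.
\end{proof}

\subsection{Blocks and the shift}

From now on, $M\geq4D+40$ is an integer and $n$ is large in terms of $M$. Let $q$ be the power of $2$ with $M\leq n/q<2M$, and put $K=\lfloor n/q\rfloor$, so that $M\leq K<2M$. Take $\Omega=\Z/n\Z=\{0,\dots,n-1\}$. Identify $X=\F_q$ with $\{0,\dots,q-1\}$ by any bijection, and write $(x,i)$ for the point $x+iq$ when $0\leq i<K$. The sets $X_i=X\times\{i\}$ are the \emph{blocks}. The set $Y=X\times[5]$ will be $X_0\cup X_2\cup X_4\cup X_6\cup X_8$.

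We use three kinds of permutations of $\Omega$.
\begin{itemize}
\item The \emph{shift} $a$ adds $q/2$. It is even, being the square of the map that adds $q/4$.
\item For $0\leq i\leq K-2$, the involution $\tau_i$ exchanges $(x,i)$ and $(x,i+1)$ for all $x$. It is even, and $\tau_i=a^{2i}\tau_0a^{-2i}$.
\item For $g\in\Alt(X)$, the permutation $g^\sharp$ acts as $g$ on $X_0$, as $g^{-1}$ on $X_1$, and trivially elsewhere.
\end{itemize}

\subsubsection{Packing}

Let $L$ be the odd number in $\{K-3,K-2\}$. One permutation of $\Omega$ can store $L-2$ permutations of $X$, together with $\tau_0$.

\begin{lemma}\label{lem:pack}
For any $g_2,\dots,g_{L-1}\in\Alt(X)$ there is $p\in\Alt(\Omega)$ such that
\[
    p^L=\tau_0\qquad\text{and}\qquad a^{-2i-2}\left(\tau_{i+1}\,p\,\tau_i\,p^{-1}\right)a^{2i+2}=g_i^\sharp\quad\text{for }2\leq i\leq L-1.
\]
\end{lemma}

\begin{proof}
Put $\sigma_2=1$ and $\sigma_{i+1}=g_i\sigma_i$ for $2\leq i\leq L-1$, and let $\sigma_{L+1}=(\sigma_L\cdots\sigma_2)^{-1}$. Let $p$ agree with $\tau_0$ on $X_0\cup X_1$, let
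\[
    p(x,i)=(\sigma_ix,i+1)\quad\text{for }2\leq i\leq L,\qquad p(x,L+1)=(\sigma_{L+1}x,2),
\]
and let $p$ fix all other points. It is even, since $q$ and the $\sigma_i$ are even. It permutes the $L$ blocks $X_2,\dots,X_{L+1}$ cyclically, and $\sigma_{L+1}\cdots\sigma_2=1$, so $p^L$ is trivial on them. As $L$ is odd, $p^L=\tau_0$.

For $2\leq i\leq L-1$, the involution $p\tau_ip^{-1}$ exchanges $(\sigma_ix,i+1)$ with $(\sigma_{i+1}x,i+2)$, that is, $(y,i+1)$ with $(g_iy,i+2)$. So $\tau_{i+1}p\tau_ip^{-1}$ acts as $g_i$ on $X_{i+1}$, as $g_i^{-1}$ on $X_{i+2}$, and trivially elsewhere. Conjugating by the shift moves these blocks to $X_0$ and $X_1$.
\end{proof}

\subsubsection{Spreading}

The shift moves by half a block so that successive translates of $X_0$ overlap. This lets us spread one involution over a whole interval.

\begin{lemma}\label{lem:spread}
Let $J=\{0,\dots,n'-1\}$ with $q\leq n'\leq n$, and let $\beta\in\Alt(J)$ be an involution that moves exactly $q/4$ points. Every element of $\Alt(J)$ is a product of $O(n'/q)$ conjugates $w\beta w^{-1}$, where each $w$ is a product of $O(n'/q)$ elements of $\Alt(X_0)\cup\{a,a^{-1}\}$.
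\end{lemma}

\begin{proof}
Cut $J$ into consecutive intervals $I_0,\dots,I_m$ of length $q/2$, the last one possibly shorter. Let $A\subseteq J$ have $q/4$ points. If $A\subseteq I_0\cup\dots\cup I_{j+1}$, then some even permutation of $I_j\cup I_{j+1}$ moves $A$ into $I_0\cup\dots\cup I_j$, because $|I_j|\geq|A|+2$. This permutation has the form $a^jw_ja^{-j}$ with $w_j\in\Alt(X_0)$. Doing this for $j=m-1,\dots,0$, we move $A$ into $X_0$ by the product
\[
    w_0\,a\,w_1\,a\cdots a\,w_{m-1}\,a^{-(m-1)},
\]
which has length $O(n'/q)$. Any two involutions of $X_0$ that move $q/4$ points are conjugate in $\Alt(X_0)$. So every involution of $J$ that moves $q/4$ points has the form $w\beta w^{-1}$ with $w$ as in the statement.

By (I), every element of $\Alt(J)$ is a product of $O(n'/q)$ involutions, each made of an even number $2j\leq q/8$ of disjoint transpositions. Write such an involution as $\beta_1\beta_2$, with $j$ transpositions in each factor. Let $\beta_0$ consist of $q/8-j$ disjoint transpositions on other points of $J$. Then $\beta_1\beta_2=(\beta_1\beta_0)(\beta_0\beta_2)$ is a product of two involutions that move $q/4$ points.
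\end{proof}

\subsection{The generators}\label{sub:gen}

Let $d\geq2$, and put $e=\lceil d/M\rceil$ and $d'=d-2(e-1)$. Since $2(e-1)<2d/M\leq4(d-1)/M$, we have
\begin{equation}\label{eq:dprime}
    d'-1\geq\left(1-\frac4M\right)(d-1)\geq\frac d4 .
\end{equation}
In particular $d'\geq2$. For $d\leq M$ we simply have $e=1$ and $d'=d$. Put
\[
    r=(d'-1)(L-2)-2D,
\]
and note that $r\geq(d'-1)(L-2)/2$, since $L-2\geq M-5\geq4D$. Let $T\subseteq\Alt(X)^r$ be given by Lemma~\ref{lem:coset}, and let $G=\Alt(\Omega)^T$.

We define $s_1,\dots,s_{d'}\in G$. The first is $s_1=\Delta(a)$. Each of $s_2,\dots,s_{d'}$ is obtained by applying Lemma~\ref{lem:pack} in every coordinate, and so it has $L-2$ \emph{slots}, each of which stores an element of $\Alt(X)^T$. We fill the slots as follows.
\begin{enumerate}
\item By (K) and (O), the group $\Alt(X)$ has a tuple $([y_1,z_1],\dots,[y_D,z_D])$ with gap at least $\epsilon_0$. We store the constant elements $\Delta(y_j)$ and $\Delta(z_j)$ in $2D$ slots of $s_2$.
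\item In the other $r$ slots we store $g_1,\dots,g_r$, where $g_i\in\Alt(X)^T$ has the entry $h_i$ in the coordinate $h$. We write $s_{l(i)}$ for the generator that stores $g_i$.
\end{enumerate}
The $d$-tuple $\Sigma$ consists of $e$ copies of $s_1$, $e$ copies of $s_2$, and $s_3,\dots,s_{d'}$.

Let us count the factors. We have $L-2\geq K-5$ and $Kq\geq n-q$, so
\[
    rq\geq(d'-1)(K-5-2D)q\geq(d'-1)\left(1-\frac{2D+6}M\right)n .
\]
Moreover $q>n/(2M)$, so $(1-2/M)\log q-3\geq(1-3/M)\log n$ when $n$ is large in terms of $M$. Lemma~\ref{lem:coset} and \eqref{eq:dprime} therefore give
\begin{equation}\label{eq:size}
    \log|T|\geq\left(1-\frac{2D+13}M\right)(d-1)n\log n .
\end{equation}

\subsection{The spectral gap}

\begin{proposition}\label{prop:gap}
The tuple $\Sigma$ has spectral gap $\gg M^{-7}$ in $G$.
\end{proposition}

\begin{proof}
Take a unit vector in a nontrivial irreducible representation of $G$, and put $\En=\En(\Sigma)$ and $\alpha=\sqrt{M\En}$. Since $s_1$ and $s_2$ occur at least $d/M$ times in $\Sigma$, we have $\delta(s_1),\delta(s_2)\ll\alpha$.

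\emph{The slots.} By Lemma~\ref{lem:pack}, $\Delta(\tau_i)=s_1^{2i}s_2^Ls_1^{-2i}$, so $\delta(\Delta(\tau_i))\ll M\alpha$ for all $i$. By the same lemma, if $g\in\Alt(X)^T$ is stored in $s_l$, then
\begin{equation}\label{eq:slot}
    \delta(g^\sharp)\ll\delta(s_l)+M\alpha,
\end{equation}
where $\sharp$ is applied in each coordinate.

\emph{The diagonal.} We use a commutator trick like that of \cite[Sec.~5]{RSW06}. The permutation $y_j^\sharp$ is supported on $X_0\cup X_1$, and $\tau_1z_j^\sharp\tau_1$ is supported on $X_0\cup X_2$. Their commutator therefore acts as $[y_j,z_j]$ on $X_0$ and trivially elsewhere. By \eqref{eq:slot} with $l=2$ and by \eqref{eq:gap},
\begin{equation}\label{eq:diag}
    \delta\bigl(\Delta(\Alt(X_0))\bigr)\ll M\alpha .
\end{equation}
Lemma~\ref{lem:spread}, with $n'=10q$ and $\beta\in\Alt(X_0)$, now gives $\delta(\Delta(\Alt(Y)))\ll M\alpha$.

\emph{The subgroup $B$.} For $1\leq i\leq r$, put
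\[
    \gamma_i=\prod_{j=0}^4s_1^{4j}\,g_i^\sharp\,s_1^{-4j}.
\]
In the coordinate $h$, this element acts as $h_i$ on each of the five blocks of $Y$. By \eqref{eq:slot}, $\delta(\gamma_i)\ll\delta(s_{l(i)})+M\alpha$. Each generator has $L-2$ slots, so by \eqref{eq:dprime},
\[
    \E_i\,\delta(s_{l(i)})^2\leq\frac{L-2}r\cdot2d\En\leq\frac{4d\En}{d'-1}\leq16\En .
\]
Proposition~\ref{prop:core} thus gives $\delta(B)\ll M^2\alpha$.

\emph{One factor.} Some direct factor $G_h\cong\Alt(\Omega)$ of $G$ acts nontrivially. It is normal and the representation is irreducible, so it has no nonzero fixed vectors, and $\delta(G_h)\geq1$ by \eqref{eq:proj}. Choose an involution $b\in\Alt(5)$ and a set $X'\subseteq X$ of size $q/16$, and let $f$ be the indicator function of $X'\times\{h\}$. Then $\beta=b^f$ lies in $B\cap G_h$ and moves exactly $q/4$ points of $\Omega$. Apply Lemma~\ref{lem:spread} with $n'=n$. Conjugation by $w$ inside $G_h$ is the same as conjugation by $\Delta(w)$, and $\delta(\Delta(w))\ll M^2\alpha$ by \eqref{eq:diag}. Hence
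\[
    1\leq\delta(G_h)\ll M\left(\delta(B)+M^2\alpha\right)\ll M^3\alpha=\sqrt{M^7\En}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alt}]
Take $M=\lceil(4D+40)/\eta\rceil$. By \eqref{eq:size}, $\Alt(n)^t$ is a quotient of $G$ for $n$ large in terms of $\eta$. By Proposition~\ref{prop:gap}, the image of $\Sigma$ has gap $\gg\eta^7$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ceiling}]
We have $\log t_d(\Alt(n))\leq(d-1)n\log n$. So for large $n$, Theorem~\ref{thm:alt} applies with $d+1$ generators and $\eta=1/d$. The finitely many remaining groups are $(d+1)$-generated, and so they have positive gaps.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
The groups $S^{|S|}$ have generating tuples of bounded length with gaps bounded away from $0$. For $S$ neither alternating nor Suzuki, this is \cite[Th.~1.1]{LS26}. For $S=\Alt(n)$ with $n$ large, it is Theorem~\ref{thm:alt} with $d=3$ and $\eta=1/2$, and finitely many groups do not matter. A nontrivial $d$-generated power of $S$ has $d\geq2$ and at most $|S|^{d-1}$ factors. Now apply Proposition~\ref{prop:amplify} with $m=|S|$ and $r=d-1$.
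\end{proof}

\section{Representation growth}\label{sec:growth}

We now prove Theorem~\ref{thm:main}. The lower bound is immediate from the previous section. For the upper bound we refine the count behind \eqref{eq:jez}, whose leading term comes from subgroups of small index and from primitive representations. We first show that a spectral gap reduces the number of subgroups. Then we show that the primitive representations that matter are accounted for by subgroups as well.

\subsection{Lower bounds}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}]
Let $c$ be as in Theorem~\ref{thm:alt}, and put $C=c^{-1/7}$ and $\eta=C\epsilon^{1/7}$. We may assume that $\eta<1$. For large $k$, put $n=k+1$ and $t=\lfloor n^{(1-\eta)(d-1)n}\rfloor$. Then $\Alt(n)^t\in\CC_{d,\epsilon}$. The trivial representation and the standard representations of the factors give $\Rep_k(\Alt(n)^t)\geq t+1$.
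\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:order}]
The upper bound is \eqref{eq:jez}, and for small $\epsilon$ the lower bound was just proved. For general $\epsilon$ we use the derandomized squaring of Rozenman and Vadhan \cite{RV05}.

For an $N$-tuple $\Sigma$, let $\lambda(\Sigma)$ be the largest norm of $\E_i\rho(s_i)$ over the nontrivial irreducible representations $\rho$. The gap of $\Sigma$ is at least $1-\lambda(\Sigma)$. For each $\mu>0$ there is $e$ such that for every $N\geq5$, some $e$-regular multigraph on $N$ vertices has normalized adjacency matrix $A$ within $\mu$ of the matrix with all entries $1/N$, in operator norm. For instance, take a power of the lazy Schreier graph of $\Alt(N)$ given by (K). The $eN$ products $s_is_j$ along its oriented edges form a tuple $\Sigma'$ with
\[
    \lambda(\Sigma')\leq\lambda(\Sigma)^2+\mu,
\]
as one sees by replacing $A_{ij}$ with $1/N$ in $N^{-1}\sum_{i,j}A_{ij}\langle\rho(s_j)v,\rho(s_i)^{-1}v'\rangle$.

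Start with Theorem~\ref{thm:alt} for $d_1\geq2$ generators, $\eta=1/2$, $n=k+1$ and the largest allowed $t$. Adding inverses and $2d_1$ identities gives a $4d_1$-tuple with $\lambda\leq1-c/256$. Choose $m$ and then $\mu$, depending only on $\epsilon$, so that $m$ squarings bring $\lambda$ below $(1-\epsilon)/2$. The tuple then has length $4e^md_1$. Take $d_1=\lfloor d/(4e^m)\rfloor$, and fill up to length $d$ with identities. This gives $\lambda\leq(1-\epsilon)/2+4e^m/d\leq1-\epsilon$ for large $d$. So $R_{d,\epsilon}(k)\geq\frac12(d_1-1)k\log k\gg_\epsilon dk\log k$ for large $d$ and $k$.
\end{proof}

\subsection{Subgroups of small index}

Two actions that differ in few places have an almost intertwiner, an idea of \cite{HRV93} that is also behind \cite[Th.~1.13]{Jez26}. We combine it with the erasure argument of the Singleton bound.

\begin{proposition}\label{prop:subgroups}
Let $d\geq2$, $0<\epsilon\leq1$ and $G\in\CC_{d,\epsilon}$. The number $a_j$ of subgroups of index $j$ in $G$ satisfies
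\[
    a_j\leq2^{dj}\,j^{(d-1-d\epsilon/2)j+3}.
\]
\end{proposition}

\begin{proof}
Let $\Sigma=(s_1,\dots,s_d)$ have gap at least $\epsilon$, and put $e=\lceil\epsilon dj/2\rceil-1$. Given a subgroup $H$ of index $j$, we label its cosets by $1,\dots,j$ as follows. The coset $H$ gets the label $1$. Go through the pairs $(x,l)\in[j]\times[d]$ in lexicographic order, and if $s_lx$ has no label yet, give it the next one. Since the action is transitive, each label $x$ is assigned before it is needed. There are $j-1$ \emph{new} pairs, at which a label is assigned, and $(d-1)j+1\geq e$ \emph{old} pairs.

Record which pairs are new, and record the label of $s_lx$ for all old pairs except the last $e$. There are at most $2^{dj}j^{(d-1)j+1-e}$ records. We show that subgroups with the same record are conjugate. A conjugacy class has at most $j$ members, so this will prove the proposition.

Two subgroups with the same record give two transitive actions on $[j]$ that disagree on at most $e$ pairs $(x,l)$. Let $G$ act on $[j]\times[j]$ by the product of these actions, and let $v$ be the indicator function of the diagonal $F$. Then $\|v\|^2=j$ and $\En(\Sigma)\leq e/d<\epsilon j/2$. By \eqref{eq:gap}, $\|v-P_Gv\|^2<j/2$, and so
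\[
    \sum_O\frac{|O\cap F|^2}{|O|}=\|P_Gv\|^2>\frac j2,
\]
where $O$ runs over the orbits. The size of each orbit is a multiple of $j$. If all sizes were at least $2j$, the sum would be at most $j^2/(2j)=j/2$. So some orbit has size $j$, and it is the graph of an isomorphism between the two actions.
\end{proof}

\subsection{Primitive representations}

Recall that an irreducible representation is \emph{primitive} if it is not induced from a proper subgroup. Its image in $\PGL_m(\C)$ is then called \emph{quasiprimitive}. We need the following results. The facts (Q), (L) and (C) are from \cite{Jez26}, and (C) builds on Collins \cite{Col08}.
\begin{itemize}
\item[(A)] If $G\in\CC_{d,\epsilon}$ and $H\leq G$ has index $j$, then $\log|H:H'|=O_\epsilon(dj)$ \cite[Th.~3.6]{LW93}, see also \cite[Prop.~5.1]{Jez26}.
\item[(Q)] For $m\geq2$, there are at most $\exp(O(\log^4m))$ conjugacy classes of quasiprimitive subgroups of $\PGL_m(\C)$ \cite[Th.~1.7]{Jez26}.
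\item[(L)] If $H$ has index $j$ in a $d$-generated finite group, then at most $|Q|^{(d-1)j}|H:H'|$ irreducible representations of $H$ have projective image conjugate to a given $Q$ \cite[Lems.~2.3, 2.4 and proof of Th.~2.5]{Jez26}.
\item[(C)] Let $\Gamma\leq\GL_m(\C)$ be finite and primitive with $m\geq2$ and projective image $Q$. Let $E_1,\dots,E_s$ be its subnormal quasisimple subgroups, and put $S_i=E_i/Z(E_i)$. Each $E_i$ acts as a multiple of a faithful irreducible representation of degree $m_i\geq2$, and $\prod_im_i$ divides $m$. Moreover $|Q|\leq\exp(O(\log^2m))\prod_i|S_i|$, and $\log|S_i|=O(\log^2m_i)$ unless $S_i$ is alternating \cite[Lems.~3.2, 3.7, 3.12]{Jez26}.
\item[(R)] For large $n$, the only nontrivial irreducible projective representation of $\Alt(n)$ of degree less than $2n$ is the standard representation $\st$, of degree $n-1$ \cite{Ras77,Wag77}.
\end{itemize}

\begin{lemma}\label{lem:dichotomy}
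Let $\sigma$ be a primitive irreducible representation of degree $m$ of a finite group $H$, with projective image $Q$. Then one of the following holds.
\begin{enumerate}
\item $\log|Q|\leq\frac12m\log m+O(m)$.
\item We have $m\geq2$ and $|Q|\leq(m+1)!$, and $\sigma$ is a constituent of $\Ind_{H_0}^H\chi$ for a subgroup $H_0$ of index $m+1$ and a linear character $\chi$ of $H_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Jordan's theorem, $|Q|$ is bounded when $m$ is, so we may assume that $m$ is large. Apply (C) to $\Gamma=\sigma(H)$. By (C) and (R), $\log|S_i|\leq m_i\log m_i+O(m_i)$ for every $i$. If no $m_i$ equals $m$, then $\sum_im_i\leq m/2+2$, because the $m_i$ are at least $2$ and their product divides $m$. This gives (1).

Otherwise $s=1$, and $E_1$ is normal and irreducible. Again (1) holds unless $S_1\cong\Alt(n)$ with $n>m/2$. In that case $n=m+1$ by (R), and since $E_1$ is perfect, we may assume that $E_1=\st(\Alt(n))$. The action of $H$ on $E_1$ gives a homomorphism $\phi$ from $H$ to the automorphism group $\Sym(n)$ of $\Alt(n)$, and its image contains $\Alt(n)$. By Schur's lemma, $\sigma=\chi\otimes(\st\circ\phi)$ for a linear character $\chi$ of $H$. So $Q$ embeds in $\Sym(n)$, and (2) holds with $H_0$ the stabilizer of a point.
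\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main}]
Let $G\in\CC_{d,\epsilon}$. By monotonicity we may assume that $k\geq3$. Put $\omega=(1-\epsilon/2)(d-1)$, so that $\omega\geq(d-1)/2$. By Proposition~\ref{prop:subgroups},
\begin{equation}\label{eq:aj}
    \log a_j\leq\omega j\log j+O(dj).
\end{equation}
Every irreducible representation $\rho$ of degree at most $k$ is induced from a primitive representation $\sigma$ of degree $m$ of a subgroup $H$ of index $j$, where $jm\leq k$. There are at most $k^2$ pairs $(j,m)$, so we may fix one. By (A), (Q), (L) and \eqref{eq:aj}, the number of $\rho$ for which the projective image $Q$ of $\sigma$ has order at most $N$ has logarithm at most
\begin{equation}\label{eq:count}
    \omega j\log j+(d-1)j\log N+O_\epsilon(dk).
\end{equation}

Suppose first that $\sigma$ is as in Lemma~\ref{lem:dichotomy}(1). Since $(d-1)/2\leq\omega$, the bound \eqref{eq:count} is at most
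\[
    \omega(j\log j+jm\log m)+O_\epsilon(dk)\leq\omega k\log k+O_\epsilon(dk).
\]

Suppose next that $\sigma$ is as in Lemma~\ref{lem:dichotomy}(2) and $m<\log k$. Then $j\leq k/2$ and $j\log|Q|\leq k\log\log k+O(k)$. So \eqref{eq:count} is at most
\[
    \tfrac12\omega k\log k+(d-1)k\log\log k+O_\epsilon(dk)\leq\omega k\log k+O_\epsilon(dk).
\]

Finally, suppose that $\sigma$ is as in Lemma~\ref{lem:dichotomy}(2) and $m\geq\log k$. Then $\rho$ is a constituent of $\Ind_{H_0}^G\chi$, where $H_0$ has index $j'=j(m+1)\leq k+k/\log k$ in $G$. There are $a_{j'}$ choices for $H_0$, at most $\exp(O_\epsilon(dk))$ choices for $\chi$ by (A), and at most $j'$ constituents. Since $j'\log j'\leq k\log k+O(k)$, the bound \eqref{eq:aj} gives $\omega k\log k+O_\epsilon(dk)$ once more.
\end{proof}

\end{document}
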